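\documentclass[10pt,leqno,a4paper]{article}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[totalheight=22 true cm, totalwidth=14 true cm]{geometry}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{conj}[thm]{Conjecture}
\theoremstyle{definition}
\newtheorem{exa}[thm]{Example}
\newtheorem{notation}[thm]{Notation}
\numberwithin{equation}{thm}

\def\Z{{\mathbb Z}}
\def\Q{{\mathbb Q}}
\def\Qb{{\overline{\mathbb Q}}}
\def\Cp{{\mathbb C}_p}
\def\PP{{\mathbb P}}
\def\DD{{\mathbb D}}
\def\Gm{{\mathbb G}_m}
\def\Ga{{\mathbb G}_a}
\def\cB{{\mathcal B}}
\def\cH{{\mathcal H}}
\def\cK{{\mathcal K}}
\def\cL{{\mathcal L}}
\def\cM{{\mathcal M}}
\def\cN{{\mathcal N}}
\def\cO{{\mathcal O}}
\def\cP{{\mathcal P}}
\def\fm{{\mathfrak m}}
\def\an{{\rm an}}
\def\id{{\rm id}}
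\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\End}{End}
\def\per#1#2{\langle #1,#2\rangle}

\title{Transcendence of toric periods and exponents of differential equations on $p$-adic annuli}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\tableofcontents

\setcounter{section}{-1}
\section{Introduction}
\subsection{Residues and exponents on $p$-adic annuli}

Let $X$ be a curve and $\omega$ a rational differential on $X$, both defined over $\Qb$. The integral of $\omega$ around an annulus in the Riemann surface of $X$ is a period, and W\"ustholz's theorem \cite{Wu,HW} describes all linear relations with algebraic coefficients between such numbers. Now fix an embedding $\Qb\subset\Cp$ and let $X^\an$ be the Berkovich curve attached to $X$ over $\Cp$. If $C\subset X^\an$ is an open annulus with coordinate $t$, containing no pole of $\omega$, the counterpart of the integral is the residue $\Res_C\omega\in\Cp$, that is, the coefficient of $dt/t$ in $\omega$. When is this number transcendental? What are the linear relations between such residues, and how close can they be to integers?

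The last question comes from differential equations. A number $\alpha\in\Z_p\setminus\Z$ is called \emph{Liouville} if $\liminf|\alpha-m|^{1/|m|_\infty}<1$ as $m\to\pm\infty$ in $\Z$. For such an $\alpha$, the operator $t\,d/dt-\alpha$ has an infinite dimensional cokernel on every open annulus. This is the obstacle to Dwork's expectation that a differential operator with polynomial coefficients should have an index on an open disk (see the introduction of \cite{CM3}). Christol and Mebkhout \cite{CM1,CM2} attached an \emph{exponent} $(\alpha_1,\dots,\alpha_\mu)\in\Z_p^\mu$ to any connection of rank $\mu$ on an annulus which satisfies the \emph{Robba condition}, meaning that its local solutions have the largest possible radius of convergence. The index theorems of \cite{CM3,PP5} apply when the exponent has property {\bf NL}: none of the $\alpha_i$ and none of the $\alpha_i-\alpha_j$ is Liouville. The following conjecture was made for the line in \cite[3.3.5]{CM1}, \cite[7.7-1]{CM3}. We formulate it for any curve.

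\begin{conj}[Christol--Mebkhout]\label{CMconj}
Let $\cM$ be a vector bundle with connection on a smooth curve $X_0$ over $\Qb$, and let $C\subset X_0^\an$ be an annulus. The exponent of any subquotient of $\cM_{|C}$ satisfying the Robba condition has property {\bf NL}.
\end{conj}

The cases recorded in \cite[7.7]{CM3} are rank one on the line, due to Robba, and a partial result for hypergeometric equations. In rank one on the line the exponent is an algebraic number, and Liouville's inequality applies. The next example shows that this argument fails as soon as the rank is two.

\begin{exa}\label{hyper}
Let $a,b\in\Q\cap\Z_p$ be non-integers, and let $\tau\in\Qb$ with $0<|\tau|<1$. The form
$$\omega=(1-t)^{-a}(1-\tau/t)^{-b}\,\frac{dt}{t}$$
is a rational differential on a cyclic covering $X$ of the line. The binomial series lift the annulus $|\tau|<|t|<1$ to an annulus $C\subset X^\an$, and
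$$\Res_C\omega=\sum_{n\geq0}\frac{(a)_n(b)_n}{n!^2}\,\tau^n={}_2F_1(a,b;1;\tau)=:\xi .$$
The exponents of $\omega$ at $0,1,\tau,\infty$ are not integers, so its residues at the points of $X$ all vanish. As $|\xi-1|<1$, we have $\xi\neq0$. Theorem \ref{resthm} below therefore shows that \emph{the $p$-adic number ${}_2F_1(a,b;1;\tau)$ is transcendental and is not Liouville.}

Suppose that $p>2$ and $\tau=p^3$. On the annulus $p^{-2}<|t|<p^{-1}$ we have $\omega=\xi\,dt/t+dh$ with $\xi\in\Z_p$ and $|h|<p^{-1}$, so that $\exp h$ is analytic. On that annulus the direct image of $(\cO,d+\omega)$ on the line thus has a summand which satisfies the Robba condition and has the transcendental exponent $\xi$. For $a=b=1/2$ this direct image is the Lam\'e equation $2Qy''+Q'y'-2y=0$, with $Q=t(1-t)(t-p^3)$.
\end{exa}

Residues on annuli are best studied on algebraic groups.

\begin{defn}
Let $G$ be a connected commutative algebraic group over $\Qb$. An \emph{analytic cocharacter} of $G$ is a homomorphism $\varphi:\Gm^\an\to G^\an$ of analytic groups over $\Cp$. We write $G_\varphi$ for the smallest algebraic subgroup of $G$, defined over $\Qb$, through which $\varphi$ factors. For an invariant $1$-form $\omega$ we define $\per\omega\varphi\in\Cp$ by
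$$\varphi^*\omega=\per\omega\varphi\,du/u .$$
When $\omega$ is defined over $\Qb$, we call $\per\omega\varphi$ a \emph{toric period}.
\end{defn}

Taking products of groups, one sees that the toric periods form a $\Qb$-vector space $\cP\subset\Cp$, which contains $1$. The analytic cocharacters of an abelian variety form a lattice, whose rank is the toric rank of its semistable reduction at the chosen place \cite{BL}. We refer to \cite{An} for the place of these periods in the $p$-adic theory.

For an elliptic curve, $\varphi$ is a multiple of Tate's parametrization. In that case Bertrand proved the transcendence of the period of the first kind \cite{Be1}, and then the algebraic independence of the periods of the first and second kinds \cite{Be2}; see also \cite{Be3}. In higher dimension, arguments of Schneider--Lang type produce one transcendental number among the periods of $\varphi$, but say nothing about a given period. The known $p$-adic version of W\"ustholz's theorem \cite{Ma,FP} does not apply either, since it concerns logarithms of algebraic points of infinite order. Our main theorem determines all the linear relations, and gives a lower bound which is polynomial in the height.

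\begin{thm}\label{mainthm}
Let $\varphi$ be an analytic cocharacter of a connected commutative algebraic group $G$ over $\Qb$.
\begin{enumerate}
\item An invariant form $\omega$ defined over $\Qb$ satisfies $\per\omega\varphi=0$ if and only if its restriction to $G_\varphi$ is zero.
\item Let $\omega_1,\dots,\omega_s$ be invariant forms defined over $\Qb$, and let $\delta\geq1$. There is a constant $\gamma>0$ with the following property. Let $b_1,\dots,b_s$ be algebraic integers in a number field of degree at most $\delta$, whose complex conjugates have modulus at most $H$, where $H\geq2$. Then $\sum b_i\per{\omega_i}\varphi$ is either zero or of absolute value at least $H^{-\gamma}$.
\end{enumerate}
\end{thm}

We apply the second part to the cocharacter $(\varphi,\id)$ of $G\times\Gm$ and to the forms $\omega$ and $du/u$. For each $\xi\in\cP$ we obtain a constant $\gamma$ such that
\begin{equation}\label{NLper}
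|\xi-m|\geq(2+|m|_\infty)^{-\gamma}\qquad(m\in\Z,\ m\neq\xi).
\end{equation}
So $\cP$ contains no Liouville number. For abelian varieties we get the analogue of W\"ustholz's dimension formula.

\begin{cor}\label{abelian}
Let $A$ be a simple abelian variety over $\Qb$, of toric rank $r$. Its analytic cocharacters lift uniquely to the universal vector extension of $A$, and so pair with $H^1_{\rm dR}(A/\Qb)$. Together with $1$, the resulting periods span a $\Qb$-vector space of dimension
$$1+\frac{2r\dim A}{[\End(A)\otimes\Q:\Q]} .$$
\end{cor}

For curves the result takes the following form.

\begin{thm}\label{resthm}
Let $X$ be a smooth projective connected curve over $\Qb$, let $\omega$ be a rational differential on $X$, and let $C\subset X^\an$ be an annulus containing no pole of $\omega$.
\begin{enumerate}
\item The residue $\Res_C\omega$ belongs to $\cP$. In particular it is not Liouville.
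\item It is either transcendental or a $\Q$-linear combination of the residues of $\omega$ at its poles.
\item If the Jacobian of $X$ is simple and $X^\an\setminus C$ is connected, it is transcendental unless $\omega=df+\sum c_i\,df_i/f_i$ with $f\in\Qb(X)$, $f_i\in\Qb(X)^\times$ and $c_i\in\Qb$.
\end{enumerate}
\end{thm}

We call a connection on a curve \emph{Liouvillian} if the identity component of its differential Galois group is solvable. These are the equations which can be solved by algebraic functions, integrals and exponentials. They include all connections of rank one, in any genus and with arbitrary singularities.

\begin{thm}\label{CMthm}
Conjecture \ref{CMconj} holds for Liouvillian connections. More precisely, if $\cM$ is Liouvillian, every subquotient of $\cM_{|C}$ satisfying the Robba condition has an exponent with entries in $\cP\cap\Z_p$.
\end{thm}

\begin{cor}\label{index}
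A non-zero Liouvillian operator in $\Qb[t][d/dt]$ has finite dimensional kernel and cokernel on the ring of analytic functions on any open disk of finite radius in the affine line over $\Cp$.
\end{cor}

Theorem \ref{finite} is the corresponding statement on an arbitrary curve. The questions on residues raised at the beginning are thus answered in general. Conjecture \ref{CMconj} is not proved in general: our argument needs a commutative algebraic group, and gives nothing for an equation with Galois group ${\rm SL}_2$.

\subsection{Conventions, method and plan of the paper}

We normalize $|p|=p^{-1}$. Analytic spaces are Berkovich spaces over $\Cp$. An \emph{annulus} in a curve is an open subset with a coordinate $t$ identifying it with $\{r_1<|t|<r_2\}$, where $0<r_1<r_2<\infty$. To \emph{shrink} it is to replace $(r_1,r_2)$ by an open subinterval, which does not change residues. Invariant forms on a commutative group are identified with linear forms on its Lie algebra. The \emph{degree} of a subvariety of projective space is that of its closure.

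Theorem \ref{mainthm} is proved by estimating an interpolation determinant, in the manner of Laurent \cite{La}. Several devices are borrowed from the theory of linear forms in logarithms. These are Philippon's zero estimate \cite{Ph}, the extrapolation on derivatives used in the periodic case by Philippon and Waldschmidt \cite{PW}, Hirata-Kohno's auxiliary factor $\Ga$ \cite{Hi}, and Chudnovsky's use of formal logarithms as developed in \cite{DH,Ga}. With the last device, the only troublesome denominators are products of a bounded number of integers, as in the estimates of Dwork and Robba \cite{DR}. Section \ref{Local} contains this material.

The analytic gain is obtained in section \ref{Schwarz}. We pull back by $u\mapsto u^m$ on one fixed annulus of $\Gm$, so that a zero at $u=1$ produces a zero at every $m$-th root of unity. For each order of derivation, the gain is proportional to $m$, while the arithmetic loss is proportional to $\log m$. Section \ref{Linear} compares the two and proves theorem \ref{mainthm} and corollary \ref{abelian}. In section \ref{Residues} we attach to an annulus a cocharacter of a generalized Jacobian, and prove theorem \ref{resthm}. Section \ref{Equations} recalls what we need about connections on annuli and treats Liouvillian equations.

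\section{Invariant forms in local coordinates}\label{Local}

\subsection{The auxiliary functions}

\begin{notation}\label{setting}
Until the end of the proof of proposition \ref{key}, we fix $G$, $\varphi$, $\omega_1,\dots,\omega_s$ and $\delta$ as in theorem \ref{mainthm}, and we assume that $\varphi$ is not trivial. A form $\beta=\sum b_i\omega_i$ is \emph{of size at most $H$} if the $b_i$ are as in part 2 of that theorem. Since $|b_i|\leq1$, all these forms lie in a bounded subset of the dual of $\Lie G\otimes\Cp$. We let $v\in\Lie G\otimes\Cp$ be the image of $u\,d/du$ under $\varphi$, so that $\per\beta\varphi=\beta(v)$.

The letters $c,c_0,c_1,\dots$ denote constants $\geq1$, and the value of $c$ may change from line to line. They depend only on the data just fixed and on auxiliary choices made once and for all. They never depend on $\beta$, on $H$, or on the parameters $k,\lambda,D,T$ introduced below.
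\end{notation}

Let $U$ be the maximal vector subgroup of $G$, and let $\pi:G\to S=G/U$ be the projection. Put $n=\dim G$ and $g=\dim S$. We have $\pi_*v\neq0$, and in particular $g\geq1$. Indeed, otherwise $\pi\circ\varphi$ would be constant and $\varphi$ would factor through $U$, whereas a Laurent series $f$ with $f(uu')=f(u)+f(u')$ is zero.

The $U$-torsor $\pi$ has a section $\sigma$ over an affine neighborhood of $0$, with $\sigma(0)=0$. Put
$$y(Q)=Q-\sigma\pi(Q)\in U\cong\Ga^{n-g}.$$
Choose local parameters $x=(x_1,\dots,x_g)$ of $S$ at $0$, and view them also as functions on $G$. We embed $G$ as a locally closed subvariety of $\PP^N$ in such a way that $0=(1:0:\dots:0)$ and
$$(X_1/X_0,\dots,X_n/X_0)=(x,y).$$
To do so, start from any embedding, write $x$ and $y$ as quotients of forms of one degree with a common denominator not vanishing at $0$, and add to these forms a basis of the forms of that degree vanishing at $0$. Let $K$ be a number field over which $G$, the $\omega_i$ and these choices are defined.

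For an invariant form $\beta$ over $\Cp$, let $\ell_\beta\in\Cp[[x]]$ be the primitive of $\sigma^*\beta$ without constant term. This series converges near $0$ and is linear in $\beta$. Identifying $U$ with its Lie algebra, we have, for $Q$ near $0$,
$$\ell_\beta(x(Q))=\beta(\log_GQ)-\beta(y(Q)).$$

Our parameters are integers $\lambda\geq1$ and $D$, and we set
\begin{equation}\label{params}
J=\lambda^g,\qquad D\geq J,\qquad D'=(g+1)D,\qquad L=JD^g,\qquad T=\kappa\lambda D .
\end{equation}
The constant integer $\kappa$ will be fixed in proposition \ref{zero}. The pair $(I,j)$ runs over the $L$ elements of $\{0,\dots,D-1\}^g\times\{0,\dots,J-1\}$. For $a=(a_{I,j})\in\Cp^L$ we define
\begin{align*}
F_{a,\beta}&=\sum a_{I,j}\,x^I\ell_\beta^{\,j},\\
P_{a,\beta}(Z;X)&=\sum a_{I,j}\,X_0^{D'-|I|-j}X_1^{I_1}\cdots X_g^{I_g}\,\bigl(ZX_0-\beta(X_{g+1},\dots,X_n)\bigr)^j ,
\end{align*}
where $\beta(X_{g+1},\dots,X_n)$ is the restriction of $\beta$ to $\Lie U$, written in coordinates. The polynomial $P_{a,\beta}$ has degree less than $J$ in $Z$ and is homogeneous of degree $D'$ in $X$. If $Q$ is near $0$ and the vector $X$ lies on the line defined by $Q$, then
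\begin{equation}\label{PF}
P_{a,\beta}\bigl(\beta(\log_GQ);X\bigr)=X_0^{D'}F_{a,\beta}(x(Q)).
\end{equation}

For a power series $F$ in $g$ variables, let $\|F\|_T$ be the largest absolute value of its coefficients of total degree at most $T$. This seminorm is submultiplicative. If $F$ is bounded by $1$ on the closed polydisk of radius $\rho\leq1$, then $\|F\|_T\leq\rho^{-T}$. Applying this to the monomials in a fixed convergent substitution $\psi$ with $\psi(0)=0$, we get
\begin{equation}\label{subst}
\|F\circ\psi\|_T\leq c^T\|F\|_T .
\end{equation}

\subsection{The zero estimate}

We embed $\Ga\times G$ in $\PP^1\times\PP^N$. For a subvariety $V$, let $\cH(V;J,D')$ be the degree of its closure with respect to $\cO(J,D')$. We use the following case of \cite[Th\'eor\`eme 2.1]{Ph}, over the field $\Cp$.

\begin{thm}[Philippon]\label{Philippon}
Let $W$ be a subspace of $\Lie(\Ga\times G)$. Let $P$ be a polynomial of bidegree $(J,D')$, not identically zero on $\Ga\times G$, which vanishes at the origin to order at least $(n+1)T'+1$ along $\exp W$. Then there is a connected algebraic subgroup $B'\neq\Ga\times G$ such that
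$$\binom{T'+r}{r}\,\cH(B';J,D')\leq c\,\cH(\Ga\times G;J,D'),\qquad r=\dim W/(W\cap\Lie B'),$$
where $c$ depends only on the embedding of $G$.
\end{thm}

For a connected algebraic subgroup $B$ of $G_{\Cp}$, let $B^{\rm t}$ be the Zariski closure of its torsion subgroup. That torsion subgroup is isomorphic to $(\Q/\Z)^{\epsilon(B)}$, where the integer $\epsilon(B)$ is zero only if $B$ is a vector group. It is divisible and consists of algebraic points. Hence $B^{\rm t}$ is connected and defined over $\Qb$.

\begin{lemma}\label{finitely}
As $B$ runs over the connected subgroups of degree at most a given number $\Delta$, only finitely many groups $B^{\rm t}$ occur.
\end{lemma}
\begin{proof}
Fix an integer $M>\Delta^2$. Since $G[M]$ is finite, it is enough to show that $B_1[M]=B_2[M]$ implies $B_1^{\rm t}=B_2^{\rm t}$. By B\'ezout's inequality, $B_1\cap B_2$ has at most $\Delta^2$ components. If $B_3$ is its identity component, counting $M$-torsion points gives $M^{\epsilon(B_i)}\leq\Delta^2M^{\epsilon(B_3)}$ for $i=1,2$. So $\epsilon(B_i)=\epsilon(B_3)$, and the three groups have the same torsion points.
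\end{proof}

\begin{prop}\label{zero}
There is an integer $\kappa\geq1$ and, for each $\lambda$, a finite set $\cB_\lambda$ of non-zero connected subgroups of $G$ defined over $\Qb$, with the following property. If $\beta$ vanishes on no member of $\cB_\lambda$, then for every $D\geq J$ the $L$ series $x^I\ell_\beta^{\,j}$ are linearly independent modulo terms of degree $>T$.
\end{prop}
\begin{proof}
Take $\kappa=(n+1)\kappa'$ and $T'=\kappa'\lambda D$, for an integer $\kappa'$ to be chosen. Suppose that $F_{a,\beta}$ has order $>T$ for some $a\neq0$. The functions $x_1,\dots,x_g$ and $Z-\beta(y)$ are algebraically independent, so $P_{a,\beta}$ is not identically zero on $\Ga\times G$. By (\ref{PF}), theorem \ref{Philippon} applies with
$$W=\{(\beta(z),z)\ :\ z\in\Lie G\}.$$
It gives a subgroup $B'$ with
$$(\kappa'\lambda D)^r\,\cH(B';J,D')\leq c_0\,JD^n ,$$
where $c_0$ does not depend on $\kappa'$. We choose $\kappa'>c_0$. Let $B$ be the projection of $B'$ to $G$, and put $b=\dim B$. The intersection $B'\cap\Ga$ is either $\Ga$ or $0$.

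In the first case $B'=\Ga\times B$. Then $r=n-b\geq1$ and $\cH(B';J,D')\geq JD^b$. We get $(\kappa'\lambda)^r\leq c_0$, which is false.

So $B'$ is the graph of a homomorphism $\chi:B\to\Ga$, and $\cH(B';J,D')\geq D^b\deg B$. If $d\chi\neq\beta_{|B}$, then $r=n-b+1\geq1$, and we get $(\kappa'\lambda)^r\leq c_0J/D\leq c_0$, which is false again. Therefore $d\chi=\beta_{|B}$, $r=n-b$, and
$$(\kappa'\lambda)^{n-b}\deg B\leq c_0\lambda^g .$$
This forces $n-b<g$, that is $b>\dim U$. Hence $B$ is not a vector group, and $B^{\rm t}\neq0$. The homomorphism $\chi$ kills torsion points, so $\beta$ vanishes on $B^{\rm t}$. Finally $\deg B\leq c_0\lambda^g$. We take for $\cB_\lambda$ the set of non-zero groups $B^{\rm t}$ with $\deg B\leq c_0\lambda^g$, which is finite by lemma \ref{finitely}.
\end{proof}

\subsection{A lower bound for minors}

Let ${\bf M}_\beta$ be the matrix whose $L$ columns list the coefficients of degree at most $T$ of the series $x^I\ell_\beta^{\,j}$.

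\begin{lemma}\label{liouville}
If $\beta$ has size at most $H$, every non-zero minor $\Delta$ of order $L$ of ${\bf M}_\beta$ satisfies
$$\log|\Delta|\geq-cL\,\bigl(T\log(2\lambda)+J\log H\bigr).$$
\end{lemma}
\begin{proof}
Write $\sigma^*\omega_i=\sum_rf_{ir}\,dx_r$. The series $f_{ir}\in K[[x]]$ are algebraic. So they converge near $0$ for every complex embedding of $K$, and by Eisenstein's theorem there is an integer $\nu\geq1$ such that the series $\nu f_{ir}(\nu x)$ have integral coefficients. Applying the operator $\sum x_r\partial/\partial x_r$, we see that the homogeneous part of degree $h$ of $\ell_\beta(\nu x)$ becomes integral after multiplication by $h$.

If $h_1\geq\dots\geq h_j\geq1$ have sum at most $T$, then $h_i\leq T/i$. For $j<J$ the product $h_1\cdots h_j$ therefore divides
$$\Pi=\prod_{i=1}^{J}{\rm lcm}(1,2,\dots,\lfloor T/i\rfloor).$$
Thus the entries of $\nu^T\Pi\,{\bf M}_\beta$ are algebraic integers. By Chebyshev's bound,
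$$\log\Pi\leq cT(1+\log J)\leq cT\log(2\lambda).$$

On a small complex polydisk, the $x_r$ are bounded by $1$ and all conjugates of the $\ell_{\omega_i}$ are bounded by $1/s$. By Cauchy's inequality, the conjugates of the entries of ${\bf M}_\beta$ have modulus at most $c^TH^J$. Also $L!\leq L^L\leq c^{LT}$. So $\xi=(\nu^T\Pi)^L\Delta$ is a non-zero algebraic integer of degree at most $\delta[K:\Q]$, whose conjugates have modulus at most $\exp\bigl(cL(T\log(2\lambda)+J\log H)\bigr)$. Its norm ${\rm N}\xi$ is a non-zero rational integer, and
$$|\Delta|\geq|\xi|\geq|{\rm N}\xi|\geq|{\rm N}\xi|_\infty^{-1}.\qedhere$$
\end{proof}

\section{A Schwarz lemma along an analytic cocharacter}\label{Schwarz}

\subsection{Homogeneous coordinates on a thickened annulus}

Choose $e_2,\dots,e_g\in\Lie G\otimes\Cp$ such that $\pi_*v,\pi_*e_2,\dots,\pi_*e_g$ is a basis of $\Lie S\otimes\Cp$. For $w=(w_2,\dots,w_g)$ write $w\cdot e=\sum w_ie_i$. We take the $e_i$ so small that $w\mapsto\exp_G(w\cdot e)$ is an analytic homomorphism on the closed unit polydisk $\DD$, which is a point if $g=1$. We obtain a homomorphism
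$$\Phi:\Gm^\an\times\DD\to G^\an,\qquad\Phi(u,w)=\varphi(u)+\exp_G(w\cdot e).$$
At the point $o=(1,0)$ we use the coordinates $z=(u-1,w)$. The substitution $\psi=x\circ\Phi$ converges near $o$ and has a convergent inverse. For an integer $m$ put $\mu_m(u,w)=(u^m,mw)$, so that $\Phi\circ\mu_m=m\Phi$. Finally, fix a prime $q\neq p$, and consider the affinoid
$$Y=\{p^{-1}\leq|u|\leq p\}\times\DD ,$$
with its supremum norm $\|\cdot\|_Y$.

\begin{lemma}\label{theta}
There are an integer $d\geq2$ and a radius $\rho\in(0,1)$ such that, for every $k\geq0$, some vector $\theta^{(k)}=(\theta^{(k)}_0,\dots,\theta^{(k)}_N)\in\cO(Y)^{N+1}$ has the following properties.
\begin{enumerate}
\item At each point of $Y$, it lies on the line defined by $\Phi\circ\mu_{q^k}$ (it is allowed to vanish).
\item $\|\theta^{(k)}\|_Y\leq c^{d^k}$.
\item $|\theta^{(k)}_0|=1$ at every point of the polydisk $|z|\leq\rho$.
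\end{enumerate}
\end{lemma}
\begin{proof}
Since $Y$ is affinoid, the line bundle $\Phi^*\cO(-1)\subset\cO_Y^{N+1}$ has a section $\theta^{(0)}$ with value $(1,0,\dots,0)$ at $o$. On a Zariski neighborhood of $0$, multiplication by $q$ is given by forms $R=(R_0,\dots,R_N)$ of some degree $d\geq2$, with $R_0(1,0,\dots,0)=1$. By density, $R$ maps the line defined by any point $Q$ of $G$ into the line defined by $qQ$. Put $\theta^{(k)}=R(\theta^{(k-1)})$. Property 1 holds by induction, and property 2 follows from $\|\theta^{(k)}\|_Y\leq c\|\theta^{(k-1)}\|_Y^d$.

Let $\xi$ be the vector of the functions $(X_i/X_0)\circ\Phi$, for $1\leq i\leq N$. Choose $\rho$ so that, on $|z|\leq\rho$, the vector $\xi$ is analytic and $|\theta_0^{(0)}|=|R_0(1,\xi)|=1$. This polydisk is stable under $\mu_q$, and on it
$$\theta_0^{(k)}=\bigl(\theta_0^{(k-1)}\bigr)^d\,R_0(1,\xi\circ\mu_{q^{k-1}}).$$
This gives property 3.
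\end{proof}

\subsection{The main estimate}

From now on, $\lambda=d^k$ and $m=q^k$ for an integer $k\geq1$.

\begin{prop}\label{schwarz}
Let $\beta'$ lie in a fixed bounded set of invariant forms over $\Cp$, and suppose that $\beta'(v)=0$. Let $a\in\Cp^L$ have entries of absolute value at most $1$, and let $T_1\geq0$ be an integer. Suppose that the coefficient of $(u-1)^hw^\tau$ in $F_{a,\beta'}\circ\psi$ is zero whenever $h<T_1$ and $|\tau|\leq T$. Then
$$\|F_{a,\beta'}\|_T\leq c^T\,p^{-mT_1/2}.$$
\end{prop}
\begin{proof}
Write $F=F_{a,\beta'}$ and $\theta=\theta^{(k)}$, and consider
$$\Theta=P_{a,\beta'}\bigl(\beta'(mw\cdot e);\theta\bigr)=\sum_\tau\Theta_\tau(u)\,w^\tau\in\cO(Y).$$
By lemma \ref{theta} and (\ref{params}), we have $\|\Theta\|_Y\leq c^{J+\lambda D'}\leq c_1^T$.

Because $\beta'(v)=0$, we have $\beta'(\log_G\Phi(u,w))=\beta'(w\cdot e)$ near $o$. If $\zeta^m=1$, the map $\mu_m$ sends $(\zeta,0)$ to $o$. So (\ref{PF}) gives
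\begin{equation}\label{near}
\Theta=\theta_0^{D'}\cdot(F\circ\psi\circ\mu_m)\qquad\hbox{near }(\zeta,0).
\end{equation}
It follows that, for $|\tau|\leq T$, the function $\Theta_\tau$ vanishes to order at least $T_1$ at every $m$-th root of unity. Thus $\Theta_\tau=(u^m-1)^{T_1}f$, with $f$ analytic on $p^{-1}\leq|u|\leq p$.

Let $|\cdot|_r$ be the Gauss norm of radius $r$. For $u^m-1$ it equals $p^m$ when $r=p$, and $1$ when $r\leq1$. Hence $|f|_p\leq c_1^Tp^{-mT_1}$ and $|f|_{1/p}\leq c_1^T$. By logarithmic convexity,
$$|\Theta_\tau|_1=|f|_1\leq c_1^T\,p^{-mT_1/2}.$$
This bounds the Taylor coefficients of $\Theta_\tau$ at $u=1$, and therefore bounds $\|\Theta\|_T$, computed in the coordinates $z$.

By lemma \ref{theta}, $\|\theta_0^{-D'}\|_T\leq\rho^{-T}$. So (\ref{near}), taken at $\zeta=1$, gives
$$\|F\circ\psi\circ\mu_m\|_T\leq c^Tp^{-mT_1/2}.$$
As $m$ is prime to $p$, the substitution $\mu_m$ is an automorphism of $\Z_p[[z]]$, and it preserves $\|\cdot\|_T$. We conclude by applying (\ref{subst}) to the inverse of $\psi$.
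\end{proof}

\section{Linear forms in toric periods}\label{Linear}

\subsection{Proof of the main theorem}

\begin{prop}\label{key}
In the setting of (\ref{setting}), there are a finite set $\cB$ of non-zero connected subgroups of $G$ defined over $\Qb$, and a constant $\gamma$, such that any form $\beta$ of size at most $H$ either vanishes on a member of $\cB$ or satisfies $|\beta(v)|\geq H^{-\gamma}$.
\end{prop}
\begin{proof}
We shall take $\cB=\cB_\lambda$ with $\lambda=d^k$, for an integer $k$ chosen at the end of the proof, independently of $\beta$ and $H$. Suppose that $\beta$ vanishes on no member of $\cB_\lambda$. We may assume that $|\beta(v)|\leq1$. Let $D$ be the least multiple of $(2\kappa)^g$ which is at least $J(1+\log H)$, and put $T_1=T/(2\kappa)^g$. By proposition \ref{zero}, the matrix ${\bf M}_\beta$ has a non-zero minor $\Delta$ of order $L$. As $J\log H\leq T$, lemma \ref{liouville} gives
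\begin{equation}\label{lower}
\log|\Delta|\geq-c\,kLT .
\end{equation}

Fix an invariant form $\eta$ over $\Cp$ with $\eta(v)=1$, and put $\beta'=\beta-\beta(v)\eta$. The forms $\beta'$ stay in a bounded set and vanish at $v$. On a polydisk independent of $\beta$, the series $x_r$, $\ell_\beta$, $\ell_{\beta'}$ and $\ell_\eta$ are bounded by $1$. Moreover $\ell_\beta-\ell_{\beta'}=\beta(v)\ell_\eta$. For $a$ with entries of absolute value at most $1$, it follows that
\begin{equation}\label{perturb}
\|F_{a,\beta}\|_T\leq c^T,\qquad\|F_{a,\beta}-F_{a,\beta'}\|_T\leq c^T|\beta(v)| .
\end{equation}

The vanishing conditions of proposition \ref{schwarz} are linear in $a$. Their number is at most
$$T_1(T+1)^{g-1}\leq\frac{2^{g-1}T^g}{(2\kappa)^g}=\frac L2 .$$
They therefore define a subspace $V\subset\Cp^L$ of dimension at least $L/2$. By Gaussian elimination, there is a matrix in ${\rm GL}_L(\cO_{\Cp})$ whose first $\dim V$ columns lie in $V$. Multiplying ${\bf M}_\beta$ on the right by this matrix does not change $|\Delta|$. By (\ref{perturb}), all entries of the product are bounded by $c^T$. By (\ref{perturb}) and proposition \ref{schwarz}, those of its first $\dim V$ columns are bounded by $c^T\varepsilon$, where
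$$\varepsilon=\max\bigl(|\beta(v)|,\,p^{-mT_1/2}\bigr)\leq1 .$$
Hence $|\Delta|\leq c^{LT}\varepsilon^{L/2}$. Comparing with (\ref{lower}), we obtain
$$\log\varepsilon\geq-c_2\,kT ,$$
where $c_2$ does not depend on $k$. Now choose $k$ so large that
$$q^k\log p>2\,(2\kappa)^g\,c_2\,k .$$
Then $p^{-mT_1/2}<\exp(-c_2kT)$, and consequently $|\beta(v)|=\varepsilon\geq\exp(-c_2kT)$. Once $k$ is fixed, $T$ is at most a constant times $\log H$. The proposition follows.
\end{proof}

\begin{proof}[Proof of theorem \ref{mainthm}]
We show by induction on $\dim G$ that, for a suitable $\gamma$, any form $\beta$ of size at most $H$ either vanishes on $G_\varphi$ or satisfies $|\per\beta\varphi|\geq H^{-\gamma}$. Both parts of the theorem follow, since a form vanishing on $G_\varphi$ has period zero.

If $\varphi$ is trivial, then $G_\varphi=0$ and there is nothing to prove. Otherwise, by proposition \ref{key}, we need only consider the forms $\beta$ which vanish on one given $B\in\cB$. Choose a $\Qb$-linear projection ${\rm pr}$ from the invariant forms on $G$ onto the subspace of invariant forms on $G/B$. For such a $\beta$ we have $\beta=\sum b_i\,{\rm pr}(\omega_i)$. We apply the induction hypothesis to $G/B$, to the image $\bar\varphi$ of $\varphi$, and to the forms ${\rm pr}(\omega_i)$. Either the lower bound holds, or $\beta$ vanishes on the inverse image of $(G/B)_{\bar\varphi}$, which contains $G_\varphi$.
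\end{proof}

\subsection{Algebraic periods and abelian varieties}

\begin{cor}\label{algebraic}
Let $\omega$ be an invariant form defined over $\Qb$. If $\per\omega\varphi$ is algebraic, there are an integer $e\geq1$ and an algebraic homomorphism $\chi:\Gm\to G$ such that $\omega$ vanishes on $G_{e\varphi-\chi}$. In particular $e\per\omega\varphi=\per\omega\chi$.
\end{cor}
\begin{proof}
Let $B=(G\times\Gm)_{(\varphi,\id)}$. By theorem \ref{mainthm}, the form $\omega-\per\omega\varphi\,du/u$ vanishes on $B$. So $\omega$ vanishes on $B\cap G$. The second projection is a non-trivial character of the connected group $B$. It is non-trivial on the maximal torus of $B$, because an extension of an abelian variety by a vector group has no non-trivial character. Hence $B$ has an algebraic cocharacter $u\mapsto(\chi(u),u^e)$ with $e\geq1$, and $e\varphi-\chi$ factors through $B\cap G$.
\end{proof}

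\begin{proof}[Proof of corollary \ref{abelian}]
Let $A^\natural$ be the universal vector extension. Its space of invariant forms is $H^1_{\rm dR}(A/\Qb)$. Its pull-back by an analytic cocharacter of $A$ has an analytic section, since $H^1(\Gm^\an,\cO)=0$, and so is described by an analytic $2$-cocycle $f(u,u')$. Let $f_0(u)$ be the constant term of $f$ with respect to $u'$. Taking constant terms in the last variable of the cocycle relation gives
$$f(u,u')=f_0(u)+f_0(u')-f_0(uu').$$
So the cocharacter lifts to $A^\natural$. The lift is unique because $\Ga$ has no non-trivial analytic cocharacter.

Choose cocharacters $\varphi_1,\dots,\varphi_h$ which form a basis, over the division algebra $\End(A)\otimes\Q$, of the lattice of cocharacters tensored with $\Q$. Thus $h=r/[\End(A)\otimes\Q:\Q]$. By functoriality, their periods span all the periods of $A$. Let $G=(A^\natural)^h\times\Gm$, and let $\varphi$ be given by the lifts of the $\varphi_i$ and by $\id$. A proper abelian subvariety of $A^h$ is killed by a non-zero homomorphism $A^h\to A$, so $G_\varphi$ maps onto $A^h$. The group $G/G_\varphi$ is therefore linear. But $A^\natural$ has no non-zero homomorphism to $\Ga$ or to $\Gm$. Hence $G_\varphi$ contains $(A^\natural)^h$, and $G_\varphi=G$. By theorem \ref{mainthm}, the periods of $\varphi$ span a space of dimension $\dim G=2h\dim A+1$.
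\end{proof}

\section{Residues on annuli}\label{Residues}

\subsection{The cocharacter attached to an annulus}

Let $X$, $\omega$ and $C$ be as in theorem \ref{resthm}. Choose a divisor $\fm>0$ on $X$ with $\omega\in H^0(X,\Omega^1(\fm))$, and shrink $C$ so that it avoids the support of $\fm$. If $X^\an\setminus C$ is connected, this remains true after shrinking.

We recall some facts on the generalized Jacobian $J_\fm$, for which see \cite[Ch.~V]{Se} and \cite[Ch.~8, 9]{BLR}. It represents the functor of line bundles of degree zero on $X$ trivialized along $\fm$. Its Lie algebra is $H^1(X,\cO(-\fm))$. Serre duality identifies its invariant forms with $H^0(X,\Omega^1(\fm))$, and up to sign this identification is the pull-back by an Abel--Jacobi map. The kernel of the projection of $J_\fm$ to the Jacobian of $X$ is linear. The algebraic cocharacters of $J_\fm$ are generated by the $\chi_P$, for $P$ in the support of $\fm$, where $\chi_P$ rescales the trivialization at $P$. We have $\per\omega{\chi_P}=\pm\Res_P\omega$.

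\begin{prop}\label{cochar}
There is an analytic cocharacter $\varphi_C$ of $J_\fm$ such that $\per\omega{\varphi_C}=\Res_C\omega$ for every $\omega\in H^0(X,\Omega^1(\fm))$. If $X^\an\setminus C$ is connected, the image of $\varphi_C$ in the Jacobian of $X$ is not trivial.
\end{prop}
\begin{proof}
Choose $a\in\Cp$ with $r_1<|a|<r_2$. Let $V$ be the complement in $X^\an$ of the compact subset $\{|t|=|a|\}$ of $C$. Then $X^\an=V\cup C$, and $V\cap C$ is the disjoint union of the annuli $C^+=\{|t|>|a|\}$ and $C^-=\{|t|<|a|\}$. Glue $\cO_V$ and $\cO_C$ by the constant $u$ on $C^+$ and by $1$ on $C^-$. We get a family of line bundles $\cL_u$, parametrized by $\Gm^\an$ and trivialized along $\fm\subset V$. They have degree zero because $\cL_1$ is trivial. By relative GAGA \cite{Ko}, the family is algebraic over each affinoid of $\Gm^\an$. It therefore defines a morphism $\varphi_C:\Gm^\an\to J_\fm^\an$, which is a homomorphism because $\cL_u\otimes\cL_{u'}=\cL_{uu'}$.

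We write \v Cech cocycles for the covering $\{V,C\}$ as pairs of sections on $C^+$ and $C^-$. Up to sign, the derivative of $\varphi_C$ is the class of $(1,0)$ in $H^1(X^\an,\cO(-\fm))$. So $\per\omega{\varphi_C}$ is, up to sign, the trace of the class of $(\omega,0)$ in $H^1(X^\an,\Omega^1)$.

Put $\eta=dt/(t-a)$. The cocycle $(\eta,\eta)$ represents the image, under the connecting homomorphism, of a simple pole with residue $1$. Its trace is thus $\pm1$. The residue of $\eta$ is $1$ on $C^+$ and $0$ on $C^-$. Both components of
$$(\omega,0)-(\Res_C\omega)\,(\eta,\eta)$$
therefore have residue zero, and are exact. The class of this cocycle lies in the image of $d:H^1(\cO)\to H^1(\Omega^1)$, which is zero for a projective curve. Hence $\per\omega{\varphi_C}=\pm\Res_C\omega$, with a sign independent of $\omega$. We replace $\varphi_C$ by its opposite if necessary.

If $X^\an\setminus C$ is connected, so is $V$. A trivialization of $\cL_{-1}$ would consist of units $f_V$ and $f_C$ with $f_V=-f_C$ on $C^+$ and $f_V=f_C$ on $C^-$. Their squares would glue to a function on $X^\an$, which is constant. Then $f_V$ and $f_C$ would be non-zero constants, which is absurd. So $\cL_{-1}$ is not trivial.
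\end{proof}

\subsection{Proof of theorem \ref{resthm}}

Part 1 follows from proposition \ref{cochar} and (\ref{NLper}). Suppose that $\Res_C\omega$ is algebraic, and take $e$ and $\chi$ as in corollary \ref{algebraic}. Then $e\Res_C\omega=\per\omega\chi$ is an integral combination of the numbers $\Res_P\omega$. This proves part 2.

Under the hypotheses of part 3, the cocharacter $e\varphi_C-\chi$ has non-trivial image in the Jacobian. As the Jacobian is simple, the subgroup $B=(J_\fm)_{e\varphi_C-\chi}$ maps onto it. So $J_\fm/B$ is linear, hence a product of copies of $\Ga$ and $\Gm$. The form $\omega$ vanishes on $B$, so it comes from an invariant form on this product. Pulling back to $X$, we find that it has the stated shape. \qed

\section{Exponents and index of Liouvillian equations}\label{Equations}

\subsection{Connections on an annulus: known results}\label{review}

By a \emph{module} on an annulus $C$ we mean a vector bundle with connection. Modules form an abelian category, in which those of rank one are simple. A module satisfies the \emph{Robba condition} if, after any extension of the base field, it is trivial on every open disk contained in $C$. This condition is stable under subquotients and tensor products. It is also stable under pull-back by a morphism of annuli, since such a morphism sends each open disk into an open disk. For $\alpha\in\Z_p$, the module $\cK_\alpha=(\cO,d+\alpha\,dt/t)$ satisfies the condition, and depends only on $\alpha$ modulo $\Z$.

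We use four results from the literature.
\begin{enumerate}
\item[(A)] The exponent of a module satisfying the Robba condition is defined up to an equivalence relation which preserves property {\bf NL}, and it does not change when $C$ is shrunk. A successive extension of $\cK_{\alpha_1},\dots,\cK_{\alpha_\mu}$ has exponent $(\alpha_1,\dots,\alpha_\mu)$, up to a sign convention. A module of rank one satisfying the Robba condition is isomorphic, after shrinking, to $\cK_\alpha$ for some $\alpha\in\Z_p$. See \cite{CM2}, \cite[Ch.~13]{Ke1} and \cite[\S3.4]{Ke2}.
\item[(B)] Let $f:X'\to X$ be a finite morphism of smooth projective curves, and let $C\subset X^\an$ be an annulus. After shrinking $C$, each component $C'$ of $f^{-1}(C)$ is an annulus, finite and \'etale over $C$. This follows from simultaneous semistable reduction \cite[\S5]{ABBR}. If $e$ is the degree of $C'\to C$, then $t=t'^e(1+h)$ with $|h|<1$, for a suitable coordinate $t'$ on $C'$.
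\item[(C)] Let $\cM$ be an algebraic connection on a curve $X_0$, and let $C\subset X_0^\an$ be an annulus. Along the skeleton of $C$, the logarithms of the radii of convergence of $\cM$ are piecewise affine in $\log|t|$, with finitely many pieces. See \cite{Ba} for the smallest radius, and \cite{PP2,Ke2} for all the radii.
\item[(D)] Suppose that the logarithms of the radii of a module on $C$ are affine along the skeleton. Then the module is the direct sum of a part satisfying the Robba condition and a part with no maximal radius. If the exponent of the first part has property {\bf NL}, the de Rham cohomology of the module on $C$ is finite dimensional \cite{PP5}.
\end{enumerate}
Only (A) and (B) are needed for theorem \ref{CMthm}.

\subsection{The exponents}

The covering which makes a Liouvillian connection triangular may be wild at $p$. The following lemma shows that this does no harm.

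\begin{lemma}\label{descent}
Let $f:C'\to C$ be as in {\rm (B)}, of degree $e=p^\nu e'$ with $p\nmid e'$. Let $\cN$ be a module on $C$ satisfying the Robba condition. If $f^*\cN$ has a non-zero horizontal section, so does $\cN\otimes\cK_{j/e'}$ for some integer $j$.
\end{lemma}
\begin{proof}
The function $t_1=t'^{\,p^\nu}(1+h)^{1/e'}$ factors $f$ into finite \'etale maps of annuli $f_1:C'\to C_1$ and $f_2:C_1\to C$, where $f_2$ is given by $t=t_1^{e'}$. Put $\cN_1=f_2^*\cN$, and let $s\neq0$ be a horizontal section of $f_1^*\cN_1$.

Take a disk $E=\{|t_1-b|<|b|\}$ in $C_1$. Its inverse image $E'=\{|t'^{\,p^\nu}-b|<|b|\}$ is a single disk. Since $\cN_1$ is trivial on $E$ and $E'$ is connected, the restriction of $s$ to $E'$ is the pull-back of a horizontal section $s_0\neq0$ on $E$. The trace of $s$ along $f_1$ is a horizontal section of $\cN_1$. It is not zero, because it equals $p^\nu s_0$ on $E$. We conclude by means of the decomposition
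$$f_{2*}\cN_1=\bigoplus_{j=0}^{e'-1}\cN\otimes\cK_{j/e'}.\qedhere$$
\end{proof}

\begin{proof}[Proof of theorem \ref{CMthm}]
Let $\cN\neq0$ be a subquotient of $\cM_{|C}$ satisfying the Robba condition. We claim that, after shrinking $C$, it contains a submodule $\cK_\alpha$ with $\alpha\in\cP\cap\Z_p$. The claim then applies to the quotient as well. By induction on the rank and by (A), the module $\cN$ has an exponent with entries in $\cP\cap\Z_p$. As $\cP$ is a vector space, (\ref{NLper}) applies to these entries and to their differences, which gives property {\bf NL}.

To prove the claim, let $X$ be the smooth completion of $X_0$. By the Lie--Kolchin theorem, there is a finite covering $f:X'\to X$ over $\Qb$ such that $f^*\cM$ is, on a dense open subset of $X'$, a successive extension of connections $(\cO,d+\omega_i)$. The $\omega_i$ are rational differentials defined over $\Qb$. We shrink $C$ so that $f^{-1}(C)$ lies in this open subset and so that (B) holds, and we choose a component $C'$, of degree $e$ over $C$.

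The simple subquotients of $f^*\cN$ on $C'$ are among the modules $(\cO,d+\omega_i)$. So one of these is a submodule of $f^*\cN$, and it satisfies the Robba condition. By (A), after shrinking again, we have
$$\omega_i=\alpha'\,dt'/t'+dw/w$$
with $\alpha'\in\Z_p$ and $w$ a unit on $C'$. The residue of $dw/w$ is an integer. So theorem \ref{resthm} gives
$$\alpha'\in\Res_{C'}\omega_i+\Z\subset\cP .$$
Changing $\alpha'$ by an integer, we may assume that $\alpha_0=\alpha'/e$ lies in $\Z_p$. Then $(1+h)^{\alpha_0}$ is an analytic unit on $C'$, and so $f^*\cK_{\alpha_0}\cong\cK_{\alpha'}$. It follows that $f^*(\cN\otimes\cK_{-\alpha_0})$ has a non-zero horizontal section. By lemma \ref{descent}, $\cN$ contains $\cK_\alpha$ with $\alpha=\alpha_0-j/e'$, which belongs to $\cP\cap\Z_p$.
\end{proof}

\subsection{Finiteness of cohomology}

Let $X$ be a smooth projective connected curve over $\Qb$, let $Z\subset X$ be a finite set, and let $\cM$ be a connection on $X_0=X\setminus Z$. For an open subset $W\subset X^\an$, we write $H^*(W,\cM)$ for the hypercohomology on $W$ of the analytic de Rham complex of $\cM$, with meromorphic poles along $Z$. If $W$ does not meet $Z$, this is the usual analytic de Rham cohomology.

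\begin{thm}\label{finite}
Suppose that $\cM$ is Liouvillian, and that $W$ has a compact subset $W_0$ such that $W\setminus W_0$ is a finite disjoint union of annuli. Then $H^*(W,\cM)$ is finite dimensional.
\end{thm}
\begin{proof}
We enlarge $W_0$ by finitely many circles $\{|t|=r\}$ of these annuli. By (C), we may then assume that the annuli avoid $Z$, and that the logarithms of the radii of $\cM$ are affine along their skeleta. By theorem \ref{CMthm} and (D), the space $H^*(W\setminus W_0,\cM)$ is finite dimensional.

The terms of the meromorphic de Rham complex are filtered unions of coherent sheaves, and $X^\an$ is compact. By GAGA, $H^*(X^\an,\cM)$ is therefore the algebraic de Rham cohomology of $\cM$ over $\Cp$, which is finite dimensional. The Mayer--Vietoris sequence for the covering of $X^\an$ by $W$ and $X^\an\setminus W_0$ gives exact sequences
$$H^i(X^\an,\cM)\to H^i(W,\cM)\oplus H^i(X^\an\setminus W_0,\cM)\to H^i(W\setminus W_0,\cM),$$
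and the theorem follows.
\end{proof}

\begin{proof}[Proof of corollary \ref{index}]
Let $P$ be the operator and $W$ the disk. The kernel has dimension at most the order of $P$. Let $Z$ consist of $\infty$ and of the zeros of the leading coefficient of $P$. Let $\cO(W)[*Z]$ be the ring of meromorphic functions on $W$ with poles in $Z$. The sheaf $\cO(*Z)$ is acyclic on $W$. Theorem \ref{finite}, applied to the companion system of $P$, therefore shows that $P$ has a finite dimensional cokernel on $\cO(W)[*Z]$.

The quotient $\cO(W)[*Z]/\cO(W)$ is a finite sum of spaces $\Cp((z))/\Cp[[z]]$. On each of them $P$ has a finite dimensional kernel, because it changes the order of every pole of sufficiently high order by one fixed integer. By the snake lemma, the cokernel of $P$ on $\cO(W)$ is finite dimensional.
\end{proof}

\end{document}
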